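\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\sL}{\mathsf L}
\newcommand{\Hn}{\mathsf H(n,S)}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\step}[2]{\par\smallskip\noindent{\sc Step #1: }{\em #2}}

\title[Complete leaves of the swapping bracket]{Hitchin components are the complete leaves\\ of the swapping bracket}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
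We show that Labourie's swapping bracket defines a Poisson structure, with local Hamiltonian flows, on the infinite dimensional space of Hölder length spectra of a closed surface. We then prove that a length spectrum has a complete leaf in every finite cover if and only if it comes from a Hitchin representation, up to a cohomology class. Neither a linear representation nor a rank is assumed: completeness forces the cross ratio to be totally positive, and total positivity forces it to have finite rank. In particular there is no Hitchin cross ratio of infinite rank. The same argument characterises convex opers among smooth cross ratios.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Lab18}, Labourie introduced the swapping algebra and showed that its bracket governs both the Atiyah--Bott--Goldman structure of the Hitchin components and the Drinfel'd--Sokolov structure of opers. He proposed to regard it, heuristically, as a Poisson structure on the space of all cross ratios. The swapping bracket does not involve the integer $n$, and this raises two questions.
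\begin{itemize}
\item For a given closed surface, is there an actual infinite dimensional Poisson space, with Hamiltonian flows, having the Hitchin components of all ranks among its leaves?
\item Can the Hitchin components be recognised from this Poisson structure alone?
\end{itemize}
We answer both questions positively. The Hitchin components are exactly the leaves on which the Hamiltonian flows exist for all time, in all finite covers. Thus the groups $\mathsf{PSL}_n(\R)$, and the fact that $n$ is an integer, are consequences of one formula for the bracket of lengths. The precise statements follow.

\subsection{A Poisson structure on the space of length spectra}

Let $S$ be a closed oriented surface with an auxiliary hyperbolic metric, let $\Gamma=\pi_1(S)$, and let $\mathsf US$ be the unit tangent bundle. A {\em length spectrum} is a function $\ell(\gamma)=\int_\gamma\phi$ on oriented closed geodesics, where the {\em potential} $\phi$ is a Hölder function on $\mathsf US$. Let $\cL(S)$ be the cone of {\em proper} length spectra, those whose cross ratio vanishes at a polynomial rate on the diagonal (Definition \ref{def:proper}). It contains every spectrum with positive potential, hence the spectra of all negatively curved metrics and of all projective Anosov representations. A length spectrum is determined by its cross ratio up to $H^1(S,\R)$.

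The {\em length functions} $\sL_\gamma:\ell\mapsto\ell(\gamma)$ are linear coordinates on $\cL(S)$. We set
\begin{equation}\label{eq:bracket}
\{\sL_\alpha,\sL_\beta\}(\ell)=\sum_{p\in\alpha\cap\beta}\iota_p\,\lim_{N\to\infty}\exp\big(\ell(\alpha_p^N\beta_p^N)-N\ell(\alpha)-N\ell(\beta)\big),
\end{equation}
where $\iota_p$ is the intersection number at the transverse intersection point $p$, and $\alpha_p,\beta_p$ are the two loops based at $p$. A {\em Hamiltonian} is a finite linear combination of length functions.

\begin{main}{\sc[Poisson structure]}\label{th:A}
Let $H$ be a Hamiltonian and $\ell\in\cL(S)$.
\begin{enumerate}
\item The function $X_H(\ell):\beta\mapsto\{H,\sL_\beta\}(\ell)$ is a length spectrum.
\item The vector field $X_H$ has a unique maximal integral curve through $\ell$ in $\cL(S)$.
\item The bracket is antisymmetric and, if $\{H,f\}$ denotes the derivative of $f$ along $X_H$,
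$$\{\sL_\alpha,\{\sL_\beta,\sL_\gamma\}\}+\{\sL_\beta,\{\sL_\gamma,\sL_\alpha\}\}+\{\sL_\gamma,\{\sL_\alpha,\sL_\beta\}\}=0.$$
\end{enumerate}
\end{main}

On character varieties, Formula \eqref{eq:bracket} is a theorem about a symplectic form which is already given. It is a form of Wolpert's cosine formula \cite{Wol}, extended in \cite{Gol86,Lab18,Bri}, and by Bridgeman and Labourie \cite{BL} to Anosov representations; see also \cite{AT}. On the algebraic side, Sun \cite{Sun} showed that the rank $n$ relations generate a Poisson ideal of the swapping algebra. In Theorem \ref{th:A} there is no underlying flat bundle, and the formula is the definition. Spaces such as $\cL(S)$ have been proposed as a common home for all Hitchin components by Labourie \cite{Lab07} and Tholozan \cite{Tho}.

\subsection{Complete leaves}

The {\em leaf} of $\ell$ is the set of points reached from $\ell$ by following finitely many integral curves of Hamiltonians. A leaf is {\em complete} if all the maximal integral curves it contains are defined on $\R$. We say that $\ell$ is {\em stably complete} if, for every finite cover $S'$ of $S$, the restriction of $\ell$ to $\pi_1(S')$ has a complete leaf in $\cL(S')$.

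For $n\geq2$, let $\Hn$ be the Hitchin component \cite{Hit}, taken modulo conjugation by $\mathsf{PGL}_n(\R)$. Let $\lambda_1$ denote the spectral radius, and put
$$\cH_n(S)=\big\{\gamma\mapsto\log\lambda_1(\rho(\gamma))+h(\gamma)\ \big|\ \rho\in\Hn,\ h\in H^1(S,\R)\big\}.$$
The class $h$ appears because a formula which does not involve $n$ sees $\mathsf{GL}_n$ rather than $\mathsf{SL}_n$. Our main result is the following.

\begin{main}{\sc[Complete leaves]}\label{th:B}
For every $n\geq 2$, the set $\cH_n(S)$ is a complete leaf of $\cL(S)$, isomorphic to $\Hn\times H^1(S,\R)$ with its Goldman bracket. A point of $\cL(S)$ is stably complete if and only if it belongs to $\cH_n(S)$ for some $n\geq2$.
\end{main}

For example, if $\ell$ is half the length spectrum of a hyperbolic metric, then $s\ell$ can be twisted for a short time whatever the real number $s>0$, but it is stably complete only when $s$ is an integer.

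As in Labourie's comparison of the Goldman and swapping brackets, the proof uses arbitrarily large finite covers. We make no claim about completeness on a single surface, and we do not put a manifold structure on the other leaves.

\subsection{Total positivity and the rank}

Let $\TT=\R/\mathbb Z$. The strip $\Sigma=\{(x,y)\in\R^2\mid x<y<x+1\}$ covers the space of pairs of distinct points of $\TT$. A {\em kernel} is a continuous function $K$ on $\R^2$ which is positive on $\Sigma$, vanishes elsewhere, and satisfies $K(x+1,y+1)=K(x,y)$. Its {\em cross ratio} consists of the quantities
$$\frac{K(x,y)K(x',y')}{K(x,y')K(x',y)},\qquad x<x'<y<y'<x+1.$$
We say that $K$ is {\em $k$-positive} if, for every open interval $U$ of length $1$ and every $r\leq k$,
$$\det\big(K(x_i,y_j)\big)\geq0\quad\hbox{and}\quad\det\big(K(x_i,y_j+1)\big)\geq0$$
whenever $x_1<\dots<x_r$ and $y_1<\dots<y_r$ lie in $U$. It is {\em totally positive} if it is $k$-positive for all $k$. These conditions depend only on the cross ratio.

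We shall prove that stably complete spectra have totally positive kernels. The integer $n$ is then produced by the next result, which involves no group and no differentiability.

\begin{main}{\sc[Finite rank]}\label{th:C}
Let $K$ be a kernel such that $K(x,y)\geq c(y-x)^s$ for all $x<y$ in some interval, where $c,s>0$. Assume that $K$ is $k$-positive for some $k>s+2$. Then there are an integer $n$ with $2\leq n\leq s+1$, and continuous curves $\xi:\R\to\R^n$ and $\xi^*:\R\to\R^{n*}$, such that
$$K(x,y)=\langle\xi^*(x),\xi(y)\rangle\quad\hbox{on }\Sigma.$$
Each of these curves sends any $n$ distinct points of an open interval of length $1$ to a basis.
\end{main}

The threshold is sharp. By a theorem of Schoenberg \cite{Sch}, the kernel equal to $(\sin\pi(y-x))^s$ on $\Sigma$ is $k$-positive for $k\leq s+2$, and it has finite rank only for integer $s$. For powers of particular translation invariant kernels, the same threshold appears in the work of Karlin \cite{Kar} and Khare \cite{Kha}.

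\begin{main}{\sc[Totally positive cross ratios]}\label{th:D}
A kernel on $\TT=\partial_\infty\Gamma$ with $\Gamma$-invariant cross ratio is totally positive if and only if its cross ratio is that of a Hitchin representation in $\mathsf{PSL}_n(\R)$, for some $n\geq2$.
\end{main}

The earlier characterisations fix $n$ in advance. Those of Labourie and Guichard \cite{Lab06,Gui} and of Fock and Goncharov \cite{FG} start from a linear representation, while that of \cite{Lab07} assumes that all determinants of order $n+1$ vanish. Theorem \ref{th:D} uses one system of inequalities for all ranks, and shows that it has no solution of infinite rank.

\subsection{Opers}

A closed curve in $\mathbb P(\R^n)$ is {\em hyperconvex} if any $n$ distinct points of the circle are sent to independent lines. An oper $\partial^n+q_2\partial^{n-2}+\dots+q_n$ on $\TT$ is {\em convex} if the projective curve $\xi$ given by a basis of its solutions is closed and hyperconvex. The Hitchin opers of \cite{Lab18} are convex. The cross ratio of a convex oper is that of $|\langle\xi^*(x),\xi(y)\rangle|$, where $\xi^*$ is the osculating hyperplane.

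\begin{main}{\sc[Total positivity and opers]}\label{th:E}
Let $s>0$ and let $\kappa$ be a smooth positive function on $\TT^2$. The kernel equal to $\kappa(x,y)(\sin\pi(y-x))^s$ on $\Sigma$ is totally positive if and only if $s$ is an integer and its cross ratio is that of a convex oper of order $s+1$.
\end{main}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Length spectra and cross ratios}

This section fixes notation and recalls how a length spectrum determines a cross ratio. From now on cross ratios are written additively.

\subsection{Boxes}

We fix $o\in\mathbf H^2$ and identify $\partial_\infty\mathbf H^2$ with $\TT$ by the visual angle. Let $\cG$ be the space of oriented geodesics $g=(x,y)$, going from $x$ to $y$. A {\em box} is a product $Q=[x,x']\times[y,y']\subset\cG$ of two disjoint closed arcs, both positively oriented. For a function $F$ on $\cG$ we write
$$\Delta F(Q)=F(x,y)+F(x',y')-F(x,y')-F(x',y).$$
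The corners $(x,y)$ and $(x',y')$ cross each other. Conversely, two crossing geodesics $a$ and $g$ are these corners for a unique box $R(a,g)$. The Liouville measure is $m=\Delta\log|\sin\pi(y-x)|$. In the upper half plane it is $dx\,dy/(x-y)^2$.

For $0<\theta\leq1$, let $E_\theta$ be the Banach space of complex valued $\Gamma$-invariant functions $\mu$ on boxes, additive under subdivision of either side, such that
$$\|\mu\|_\theta=\sup_{0<m(Q)\leq1}\frac{|\mu(Q)|}{m(Q)^\theta}<\infty.$$
These norms increase with $\theta$. Cutting a box into boxes of measure at most $1$ gives
\begin{equation}\label{eq:large}
|\mu(Q)|\leq\|\mu\|_\theta\,(1+m(Q))\quad\hbox{for every box }Q.
\end{equation}

\subsection{The cross ratio of a length spectrum}

Let $\phi$ be a potential of $\ell$, and let $d(u,v)$ be the integral of $\phi$ along the segment from $u$ to $v$ in $\mathbf H^2$. Put
\begin{gather*}
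F(x,y)=\lim_{u\to x,\ v\to y}\big(d(u,v)-d(u,o)-d(o,v)\big),\\
c(\gamma,y)=\lim_{v\to y}\big(d(o,\gamma v)-d(o,v)\big),\qquad c^*(\gamma,x)=\lim_{u\to x}\big(d(\gamma u,o)-d(u,o)\big).
\end{gather*}
It is classical \cite{Otal,Led,PPS} that these limits exist. Moreover $F$ is Hölder on each compact subset of $\cG$, with an exponent depending only on that of $\phi$ and a norm bounded by a multiple of that of $\phi$. The function $c$ is a cocycle, $c(\gamma,\gamma^+)=\ell(\gamma)$, and
\begin{equation}\label{eq:gromov}
F(\gamma x,\gamma y)=F(x,y)-c^*(\gamma,x)-c(\gamma,y).
\end{equation}
The {\em cross ratio} of $\ell$ is the $\Gamma$-invariant function $\mu_\ell=\Delta F$.

\begin{proposition}\label{pr:cross}
The following hold.
\begin{enumerate}
\item If $\alpha,\beta\in\Gamma$ have crossing axes $a,b$, then
\begin{equation}\label{eq:otal}
-\mu_\ell(R(a,b))=\lim_{N\to\infty}\big(\ell(\alpha^N\beta^N)-N\ell(\alpha)-N\ell(\beta)\big).
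\end{equation}
Since axes are dense in $\cG$, the function $\mu_\ell$ depends only on $\ell$.
\item The linear map $\phi\mapsto\mu_\ell$ is bounded from each Hölder space to some $E_\theta$.
\item We have $\mu_\ell=0$ if and only if $\ell\in H^1(S,\R)=\operatorname{Hom}(\Gamma,\R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $z$ be the attracting point of $\alpha^N\beta^N$ and $z'=\beta^Nz$, so that $z\to\alpha^+$ and $z'\to\beta^+$. By \eqref{eq:gromov},
$$c(\alpha^N,z')=N\ell(\alpha)+F(\alpha^-,z')-F(\alpha^-,z),\qquad c(\beta^N,z)=N\ell(\beta)+F(\beta^-,z)-F(\beta^-,z').$$
The sum of the left hand sides is $\ell(\alpha^N\beta^N)$.

(2) Let $m(Q)\leq1$. After moving $Q$ by $\Gamma$, the triple $(x,y,y')$ lies in a fixed compact set of triples of distinct points. Then $Q$ lies in a fixed compact subset of $\cG$, and $|x-x'|\leq Cm(Q)$. The claim follows since $F$ is Hölder there.

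(3) A homomorphism has zero cross ratio by (1). If $\mu_\ell=0$, the lift of $F$ to $\Sigma$ has the form $f(x)+g(y)$. Let $\tilde\Gamma\simeq\pi_1(\mathsf US)$ be the group of lifts to $\R$ of the elements of $\Gamma$. By \eqref{eq:gromov}, $h(\gamma)=c(\gamma,y)+g(\gamma y)-g(y)$ is independent of $y$, so it is a homomorphism from $\tilde\Gamma$ to $\R$. The fibre of $\mathsf US$ is a torsion class in homology, hence $h$ factors through $\Gamma$. Taking a lift which fixes $\gamma^+$ gives $h(\gamma)=\ell(\gamma)$.
\end{proof}

\begin{definition}{\sc[Proper spectra]}\label{def:proper}
The length spectrum $\ell$ is {\em proper} if $\mu_\ell\geq s\,m-M$ on all boxes, for some $s>0$ and $M$. We denote by $\cL(S)$ the cone of proper length spectra.
\end{definition}

If $u,v$ are the feet of the common perpendicular to the corners $(x,y')$ and $(x',y)$ of a box with $m(Q)\geq1$, then $\mu_\ell(Q)=d(u,v)+d(v,u)+O(1)$, while $u$ and $v$ are at distance $m(Q)+O(1)$. Thus positive potentials give proper spectra.

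\subsection{Kernels}

The cross ratio of a kernel $K$ is now written $\mu=\Delta\log K$. Two kernels have the same cross ratio exactly when their quotient on $\Sigma$ is $f(x)g(y)$, with $f,g$ continuous and positive on $\R$. For $x_0<x<y<y_0<x_0+1$ we have
\begin{equation}\label{eq:kernel}
K(x,y)=\frac{K(x_0,y)K(x,y_0)}{K(x_0,y_0)}\,e^{-\mu([x_0,x]\times[y,y_0])}.
\end{equation}
For $\ell\in\cL(S)$, let $K_\ell$ be $e^F$ on $\Sigma$ and $0$ elsewhere. Identity \eqref{eq:kernel} and properness show that $K_\ell$ is continuous along $y=x$, and similarly along $y=x+1$. Hence $K_\ell$ is a kernel.

The two involutions
\begin{equation}\label{eq:sym}
K(x,y)\mapsto K(-y,-x),\qquad K(x,y)\mapsto K(-x,1-y)
\end{equation}
preserve $k$-positivity. The second corresponds to reversing the orientation of $\TT$, and exchanges the two families of determinants in the definition.

\section{The Poisson structure}

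In this section we prove Theorem \ref{th:A}. We first study the swapping bracket with a single geodesic, then sum over the group. The sum loses a logarithm in Hölder regularity, a loss small enough for the abstract Cauchy--Kovalevskaya theorem to apply.

\subsection{Swapping with one geodesic}

Let $a=(p,q)\in\cG$. Let $\chi_a$ be the function on $\TT$ equal to $1/2$ on the left of $a$, to $-1/2$ on its right, and to $0$ at $p$ and $q$. The {\em linking number} of $a$ and $g=(x,y)$ is $[a,g]=\chi_a(y)-\chi_a(x)$. It is antisymmetric.

We say that $\mu\in E_\theta$ is {\em $(\theta,M)$-bounded} if
$$\|\mu\|_\theta\leq M\quad\hbox{and}\quad\operatorname{Re}\mu\geq\theta\,m-M.$$
The cross ratio of a proper spectrum is $(\theta,M)$-bounded for $\theta$ small and $M$ large. If $g$ crosses $a$, we put
$$T_\mu(a,g)=e^{-\mu(R(a,g))}.$$
The geodesics which do not cross $a$ form two connected components. We put $T_\mu(a,g)=1$ on the one containing $a$, and $T_\mu(a,g)=0$ on the other. In particular
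\begin{equation}\label{eq:edge}
T_\mu(a,g)=1\hbox{ if }x=p\hbox{ or }y=q,\qquad T_\mu(a,g)=0\hbox{ if }x=q\hbox{ or }y=p.
\end{equation}
Finally let
$$W_a(g)=[a,g]\,T_\mu(a,g).$$
For a box $Q$, we denote by $Q_a$ the set of geodesics in $Q$ which cross $a$.

\begin{lemma}\label{le:one}
Let $\mu$ be $(\theta,M)$-bounded.
\begin{enumerate}
\item The function $T_\mu(a,\cdot)$ is $\theta$-Hölder on each compact subset of $\cG$, with a norm bounded in terms of $M$, $a$ and the subset.
\item If the four points defining $Q$ lie in one of the two closed arcs bounded by $p$ and $q$, then $\Delta W_a(Q)=0$.
\item For every box $Q$, $|\Delta W_a(Q)|\leq C\,m(Q_a)^\theta$, where $C$ depends only on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Treating separately the cases $m(R)\leq1$ and $m(R)>1$, we get for every box $R$
\begin{equation}\label{eq:basic}
|e^{-\mu(R)}|\leq C\big(e^{-m(R)}\big)^\theta,\qquad|1-e^{-\mu(R)}|\leq C\big(1-e^{-m(R)}\big)^\theta.
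\end{equation}
In the upper half plane with $a=(0,\infty)$, we have $T_m(a,g)=y/(y-x)$ when $g$ crosses $a$. It follows that $T_m(a,\cdot)$ is locally Lipschitz on $\cG$, and that on crossing geodesics
\begin{equation}\label{eq:cos}
|\partial_x\partial_yT_m|=\frac{|x+y|}{|y-x|^3}\leq\frac1{(y-x)^2}.
\end{equation}

(1) Suppose that $g$ and $g'$ cross $a$ and differ in only one coordinate. Then one of $R(a,g)$, $R(a,g')$ is the union of the other and of a third box. By \eqref{eq:basic},
$$|T_\mu(a,g)-T_\mu(a,g')|\leq C\,|T_m(a,g)-T_m(a,g')|^\theta.$$
Also $|T_\mu|\leq CT_m^\theta$ and $|1-T_\mu|\leq C(1-T_m)^\theta$, which gives continuity at the boundary of the set of crossing geodesics. This proves (1).

(2) Let $Q=I\times J$. Suppose that the ends of $I$ lie in one closed arc bounded by $p$ and $q$, on whose interior $\chi_a=\chi_1$, and likewise for $J$ with a value $\chi_2$. At the corners of $Q$,
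$$W_a-(\chi_2-\chi_1)T_\mu=(\chi_a(y)-\chi_2)T_\mu-(\chi_a(x)-\chi_1)T_\mu.$$
The first term on the right vanishes unless $y\in\{p,q\}$, so by \eqref{eq:edge} it depends only on $y$. The second depends only on $x$. Hence
\begin{equation}\label{eq:gauge}
\Delta W_a(Q)=(\chi_2-\chi_1)\,\Delta T_\mu(Q).
\end{equation}
The case $\chi_1=\chi_2$ is (2).

(3) Cut $I$ and $J$ at $p$ and $q$. This gives at most four boxes, and \eqref{eq:gauge} applies to each. By continuity, it is enough to show that $|\Delta T_\mu(Q)|\leq Cm(Q)^\theta$ when every geodesic of $Q$ crosses $a$. In that case there are boxes $R,R_1,R_2$ such that the boxes $R(a,g)$ of the four corners are $R$, $R\cup R_1$, $R\cup R_2$ and $R\cup R_1\cup R_2\cup Q$. Thus $\Delta T_\mu(Q)=A_\mu-B_\mu$, where
$$A_\mu=e^{-\mu(R)}(1-e^{-\mu(R_1)})(1-e^{-\mu(R_2)}),\qquad B_\mu=e^{-\mu(R)-\mu(R_1)-\mu(R_2)}(1-e^{-\mu(Q)}).$$
Clearly $B_m\leq m(Q)$, and then $A_m\leq2m(Q)$ by \eqref{eq:cos}. By \eqref{eq:basic}, $|A_\mu|\leq CA_m^\theta$ and $|B_\mu|\leq CB_m^\theta$.
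\end{proof}

\subsection{Summing over the group}

A Hamiltonian can be written $H=\sum h_\alpha\sL_\alpha$, with the $\alpha$ distinct primitive conjugacy classes. We give the weight $h_a=h_\alpha$ to each oriented lift $a$ of $\alpha$ to $\mathbf H^2$. Sums over $a$ run over these lifts. The number of lifts meeting a ball of given radius is bounded independently of its centre. By \eqref{eq:otal}, if $\beta\in\Gamma$ has axis $b$ and $\mu=\mu_\ell$, Formula \eqref{eq:bracket} reads
\begin{equation}\label{eq:X}
X_H(\ell)(\beta)=\sum_{a\ \mathrm{mod}\ \langle\beta\rangle}h_aW_a(b).
\end{equation}

\begin{proposition}{\sc[Logarithmic loss]}\label{pr:sum}
If $\mu$ is $(\theta,M)$-bounded and $m(Q)\leq1$, then
$$\sum_a|h_a\Delta W_a(Q)|\leq C\,m(Q)^\theta\big(1+|\log m(Q)|\big),$$
where $C$ depends only on $H$, $M$ and a positive lower bound for $\theta$. Consequently $Y_H(\mu)=\sum_ah_a\Delta W_a$ satisfies
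\begin{equation}\label{eq:loss}
\|Y_H(\mu)\|_{\theta'}\leq\frac{C'}{\theta-\theta'}\qquad\hbox{for }0<\theta'<\theta.
\end{equation}
\end{proposition}

\begin{proof}
Choose an upper half plane model in which $Q=I\times J$, with $I=[-\epsilon,\epsilon]$ and $J=\{|y|\geq1\}\cup\{\infty\}$. Then $m(Q)=2\log\frac{1+\epsilon}{1-\epsilon}$, so that $\epsilon<1/4$ and $\epsilon$ is comparable to $m(Q)$. By Lemma \ref{le:one}(2), a lift contributes only if it separates $I$ from $J$, or has exactly one end in $I$, or has exactly one end in $J$. We bound each term by Lemma \ref{le:one}(3).

A lift separating $I$ from $J$ meets the segment $[i\epsilon,i]$. There are $O(|\log\epsilon|)$ such lifts, and each contributes $O(\epsilon^\theta)$.

Let $a=(p,q)$ have exactly one end in $I$. If $|p-q|\geq\epsilon$, then $a$ passes at bounded distance from $i\epsilon$, so these lifts contribute $O(\epsilon^\theta)$ in total. Suppose that $2^{-j-1}\epsilon\leq|p-q|<2^{-j}\epsilon$, with $j\geq0$. One of the points $\pm\epsilon$ lies in the closed interval between $p$ and $q$, and $a$ passes at bounded distance from $\pm\epsilon+i2^{-j}\epsilon$. So there are $O(1)$ such lifts for each $j$. They satisfy $m(Q_a)=O(2^{-j}\epsilon)$, and the sum over $j$ is $O(\epsilon^\theta)$.

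The isometry $z\mapsto-\epsilon/z$ exchanges $I$ and $J$, which settles the last case. Inequality \eqref{eq:loss} follows from $t^\delta|\log t|\leq1/\delta$ for $0<t\leq1$.
\end{proof}

\subsection{A potential for the Hamiltonian vector field}

We use dual forms to geodesics, as in \cite{BL}. Let $\eta$ be a smooth odd nondecreasing function equal to $1/2$ on $[1,\infty)$. Let $\omega_a$ be the differential of $\eta$ composed with the signed distance to $a$, counted positively on the left. For every geodesic $g$, the integral $\int_g\omega_a$ converges absolutely and equals $[a,g]$. For a unit vector $v$ tangent to the geodesic $g_v$, put
$$\psi_\mu(v)=\sum_ah_a\,\omega_a(v)\,T_\mu(a,g_v).$$

\begin{proposition}\label{pr:pot}
Let $\mu$ be real and $(\theta,M)$-bounded. Then $\psi_\mu$ is a $\theta$-Hölder function on $\mathsf US$, with norm bounded in terms of $H$ and $M$. Its periods are given by the right hand side of \eqref{eq:X}, and its cross ratio is $Y_H(\mu)$.
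\end{proposition}

\begin{proof}
The term of index $a$ is invariant under the stabiliser of $a$, which acts cocompactly on its support, and the lifts form finitely many $\Gamma$-orbits. By Lemma \ref{le:one}(1), the terms are thus uniformly Hölder. Boundedly many of them are non-zero on any unit ball, which proves the first assertion. The periods are obtained by unfolding the integral along $b$.

For any potential, $\Delta F(Q)$ is the alternating sum of its integrals along the four corners of $Q$, regularised as follows. Each of the four points defining $Q$ is an end of two corners, which carry opposite signs. Along these two rays, one integrates the difference of the values of the potential at points lying on a common horocycle. Such points approach each other exponentially fast. For $\psi_\mu$, the sum over $a$ and the regularised integral therefore converge absolutely, and may be exchanged. The term of index $a$ gives $h_a\Delta W_a(Q)$.
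\end{proof}

\subsection{Proof of Theorem \ref{th:A}}

Assertion (1) is contained in Proposition \ref{pr:pot}. Assertion (2) refers to the following definition.

\begin{definition}{\sc[Integral curves]}
A path $t\mapsto\ell_t$ in $\cL(S)$ is an {\em integral curve} of $H$ if it is locally given by a continuous path of potentials in some Hölder space, and $\frac{d}{dt}\ell_t(\beta)=X_H(\ell_t)(\beta)$ for every $\beta$.
\end{definition}

We use the theorem of Nirenberg and Nishida \cite{Nir,Nis}, in the following form. Let $(B_\theta)_{\theta_1<\theta\leq\theta_0}$ be Banach spaces such that $B_\theta\subset B_{\theta'}$ and $\|\cdot\|_{\theta'}\leq\|\cdot\|_\theta$ for $\theta'<\theta$. Let $u_0\in B_{\theta_0}$ and $R>0$. Assume that, for all $\theta'<\theta$, a map $Y$ sends the ball of centre $u_0$ and radius $R$ in $B_\theta$ to $B_{\theta'}$, with norm and Lipschitz constant at most $C/(\theta-\theta')$. Then, for each $\theta<\theta_0$, the problem $u'=Y(u)$, $u(0)=u_0$ has a solution in $B_\theta$ for small time, and two solutions agree near $t=0$.

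\step1{The equation for the cross ratio.}
Let $\ell\in\cL(S)$, with $\mu_\ell\geq sm-M_0$. Take $\theta_0\leq\min(1,s/2)$ so small that $\mu_\ell\in E_{\theta_0}$, and let $\theta_0/2<\theta\leq\theta_0$. By \eqref{eq:large}, the complex ball of centre $\mu_\ell$ and radius $s/2$ in $E_\theta$ consists of $(\theta,M)$-bounded elements, with $M$ independent of $\theta$. On this ball, $Y_H(\mu)(Q)$ is holomorphic in $\mu$ for each $Q$, and \eqref{eq:loss} holds. Cauchy's inequality gives the required Lipschitz bound on the ball of radius $s/4$. Hence
\begin{equation}\label{eq:ode}
\frac{d\mu_t}{dt}=Y_H(\mu_t),\qquad\mu_0=\mu_\ell,
\end{equation}
has a unique real local solution.

\step2{Integral curves.}
Let $\phi$ be a potential of $\ell$, and let $\ell_t$ have potential $\phi+\int_0^t\psi_{\mu_\tau}d\tau$. By Proposition \ref{pr:pot}, this is a Lipschitz path in a Hölder space, and the cross ratio of $\ell_t$ is $\mu_0+\int_0^tY_H(\mu_\tau)d\tau=\mu_t$. So $\ell_t$ is an integral curve.

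Conversely, let $\ell_t$ be an integral curve through $\ell$, and $\mu_t=\mu_{\ell_t}$. By Proposition \ref{pr:cross}, $\mu_t$ is continuous in some $E_\theta$ near $t=0$. The spectrum $\ell_t$ has potential $\phi+\int_0^t\psi_{\mu_\tau}d\tau$, so $\mu_t$ solves \eqref{eq:ode}, after decreasing $\theta_0$ if necessary. This determines $\mu_t$, and then $\ell_t$. Assertion (2) follows.

\step3{The Jacobi identity.}
Antisymmetry is clear from \eqref{eq:bracket}. The swapping algebra with parameter $0$ is the commutative algebra generated by the pairs $(x,y)\in\TT^2$, with the relations $(x,x)=0$ and the bracket
$$\{(p,q),(x,y)\}_W=[(p,q),(x,y)]\,(p,y)\,(x,q).$$
Labourie proved that it satisfies the Jacobi identity \cite[Section 2]{Lab18}. We invert the non-zero generators, use logarithmic derivatives, and evaluate $(x,y)$ at $e^{F(x,y)}$. Then $\{\log a,\log g\}_W$ takes the value $W_a(g)$; when $a$ and $g$ share an end, this is \eqref{eq:edge}.

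Let $\alpha,\beta,\gamma$ be primitive, with lifts $a,b,c$. Let $J(a,b,c)$ be the value of
$$\{\log a,\{\log b,\log c\}_W\}_W.$$
Two axes which do not cross have linking number zero, so $J(a,b,c)=0$ unless $b$ and $c$ cross. If they do, the Leibniz rule gives
$$J(a,b,c)=-W_b(c)\,\Delta W_a(R(b,c)).$$
Now $\{\sL_\beta,\sL_\gamma\}$ is the finite sum of $W_b(c)=[b,c]e^{-\mu(R(b,c))}$ over the $\Gamma$-orbits of crossing pairs $(b,c)$, and $\Gamma$ acts freely on these pairs. By \eqref{eq:ode},
$$\{\sL_\alpha,\{\sL_\beta,\sL_\gamma\}\}=\sum_{(a,b,c)\ \mathrm{mod}\ \Gamma}J(a,b,c).$$
This series converges absolutely by Proposition \ref{pr:sum}. Since $J(a,b,c)+J(b,c,a)+J(c,a,b)=0$ for each triple, Assertion (3) follows. \qed

\section{Hitchin components as leaves}

We now prove the first half of Theorem \ref{th:B}.

\subsection{Hitchin representations}\label{par:hit}

We need the following known facts about a Hitchin representation $\rho$, which we lift to $\mathsf{SL}_n(\R)$.
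\begin{itemize}
\item There are equivariant hyperconvex curves $\xi$ in $\mathbb P(\R^n)$ and $\xi^*$ in $\mathbb P(\R^{n*})$, such that $\langle\xi^*(x),\xi(y)\rangle=0$ exactly when $x=y$. For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ have distinct moduli. The projector $P_\gamma$ on the top eigenline has image $\xi(\gamma^+)$ and kernel $\ker\xi^*(\gamma^-)$ \cite{Lab06}.
\item The cross ratio $\mu_\rho=\Delta\log|\langle\xi^*,\xi\rangle|$ is positive on boxes, and determines $\rho$ up to conjugacy \cite{Lab07,MZ}.
\item The function $\log\lambda_1\circ\rho$ is a length spectrum with positive potential. Locally in $\rho$, this potential and the two curves depend analytically on $\rho$ in some Hölder space \cite{Sam}, \cite[Section 6]{BCLS}.
\end{itemize}
Let $\alpha,\beta$ have crossing axes $a,b$. Then
\begin{equation}\label{eq:proj}
\frac{\rho(\alpha^N\beta^N)}{\lambda_1(\rho(\alpha))^N\lambda_1(\rho(\beta))^N}\longrightarrow P_\alpha P_\beta,
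\end{equation}
together with the derivatives with respect to $\rho$. The limit has rank one and trace $e^{-\mu_\rho(R(a,b))}$. By \eqref{eq:otal}, every spectrum $\ell=\log\lambda_1\circ\rho+h$ thus satisfies
\begin{equation}\label{eq:T}
\mu_\ell=\mu_\rho,\qquad T_{\mu_\ell}(a,b)=\tr(P_\alpha P_\beta)\in(0,1).
\end{equation}
In particular $\cH_n(S)\subset\cL(S)$, and $(\rho,h)\mapsto\ell$ is injective.

\subsection{The Hitchin leaves}

We regard $\mathcal M=\Hn\times H^1(S,\R)$ as a space of representations $e^h\rho$ in $\mathsf{GL}_n(\R)$, with the Goldman symplectic form \cite{Gol84} defined by the trace.

\begin{proposition}\label{pr:leaf}
The set $\cH_n(S)$ is a complete leaf, on which \eqref{eq:bracket} is the Goldman bracket of $\mathcal M$. Its points are stably complete.
\end{proposition}

\begin{proof}
Goldman's formula \cite{Gol86} for the invariant function $\log\lambda_1$ reads
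$$\{\sL_\alpha,\sL_\beta\}=\sum_{p\in\alpha\cap\beta}\iota_p\tr(P_{\alpha_p}P_{\beta_p});$$
see \cite{Bri}, where the additional term $-1/n$ comes from projecting to $\mathfrak{sl}_n$. By \eqref{eq:T}, this is \eqref{eq:bracket}. So the Hamiltonian flow lines in $\mathcal M$ are integral curves in $\cL(S)$.

\step1{These flows are complete.}
By \eqref{eq:T}, the derivative of $\ell_t(\beta)$ along such a line is bounded by a constant depending only on $H$ and $\beta$. On a bounded time interval, $\ell_t(\beta)$ and $\ell_t(\beta^{-1})$ are thus bounded. Their sum controls all the eigenvalues of $\rho_t(\beta)$, so $\tr\rho_t(\beta)$ and $h_t(\beta)$ are bounded. The Hitchin component is closed in the character variety, on which finitely many traces define a proper map. Hence the line stays in a compact subset of $\mathcal M$.

\step2{The differentials $d\sL_\gamma$ span the cotangent spaces of $\mathcal M$.}
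Suppose that they all vanish on a tangent vector $(\dot\rho,\dot h)$. By \eqref{eq:proj}, the derivative of $\tr(P_\alpha P_\beta)$ vanishes whenever the axes cross. By density and the regularity of the curves in $\rho$, the derivative of $\mu_\rho(Q)$ vanishes for every box.

Let $J$ be a closed arc, $y_0\in J$, and $x_1,\dots,x_n$ distinct points outside $J$. Take as coordinates the forms $\xi^*(x_i)$, normalised to be equal on $\xi(y_0)$. For $y\in J$, the ratios of the coordinates of $\xi(y)$ have the form $e^{\pm\mu_\rho(Q)}$. So, to first order, $\xi|_J$ moves by a projective vector field. These fields agree on overlapping arcs, because every arc of $\xi$ contains a projective frame. The whole curve thus moves by one projective vector field. By equivariance $\dot\rho=0$ in $T\Hn$, and then $\dot h=0$.

\smallskip
By Step 2 the orbits of the Hamiltonian flows are open in the connected manifold $\mathcal M$, so there is only one. By Step 1 and the uniqueness of integral curves, $\cH_n(S)$ is a complete leaf. Finally, the restriction of a Hitchin representation to a finite index subgroup is Hitchin.
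\end{proof}

\section{Completeness implies total positivity}

In this section we integrate the flow of a simple closed curve near one of its lifts. In infinite time, this flow performs one step of Gaussian elimination on the kernel.

\subsection{The twist flow}

Let $\alpha$ be a simple closed geodesic and $a$ a lift of $\alpha$. Every other lift cuts off an open arc of $\TT$ on the side opposite to $a$. Let $\Lambda_a$ be the complement of the union of these arcs.

\begin{proposition}{\sc[Twist formula]}\label{pr:twist}
Let $\ell_t$ be an integral curve of $\sL_\alpha$, with cross ratio $\mu_t$. For every box $Q$ defined by four points of $\Lambda_a$,
$$\mu_t(Q)=\mu_0(Q)+\Delta\log N_t(Q),\qquad\hbox{where}\quad N_t(g)=1+\big(e^{t[a,g]}-1\big)T_{\mu_0}(a,g).$$
\end{proposition}

\begin{proof}
By Lemma \ref{le:one}(2), the other lifts do not contribute to \eqref{eq:ode} on such a box, so $\frac d{dt}\mu_t(Q)=\Delta W_a(Q)$. Let $g=(x,y)$ have its ends in $\Lambda_a$, and put $\epsilon=[a,g]$ and $T_t=T_{\mu_t}(a,g)$. We must show that $N_t(g)=\exp\int_0^t\epsilon T_\tau\,d\tau$.

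If $g$ does not cross $a$, then $T_t$ is constant and equal to $0$ or $1$, and this is clear. If $g$ crosses $a=(p,q)$, then \eqref{eq:edge} gives
$$\Delta W_a(R(a,g))=W_a(a)+W_a(g)-W_a(x,q)-W_a(p,y)=\epsilon T_t-\epsilon.$$
Hence $T_t'=\epsilon T_t(1-T_t)$. The function $N=\exp\int_0^t\epsilon T_\tau\,d\tau$ then satisfies $(TN)'=\epsilon TN=N'$. Therefore $TN=e^{\epsilon t}T_0$ and $N=1+(e^{\epsilon t}-1)T_0$.
\end{proof}

\subsection{Coverings}

Restricting a spectrum to a finite cover $S'$ does not change its kernel. The weights $h_a$ of a Hamiltonian on $S$ define a Hamiltonian on $S'$, and by \eqref{eq:X} restriction sends integral curves to integral curves. It follows that stable completeness passes from a spectrum to its restrictions, and to every point of its leaf.

The next lemma plays the role of the vanishing sequences of \cite{Lab18}.

\begin{lemma}\label{le:cover}
Let $a$ be the axis of a primitive element $\alpha$ of $\Gamma$, and let $\delta>0$. There is a finite cover in which $a$ projects to a simple closed geodesic, and for which $\Lambda_a$ is $\delta$-dense in $\TT$.
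\end{lemma}

\begin{proof}
For $R>0$, the elements $\gamma\notin\langle\alpha\rangle$ such that $\gamma a$ comes within distance $R$ of $a$ form finitely many double cosets of $\langle\alpha\rangle$. Finitely generated subgroups of $\Gamma$ are separable \cite{Sco}, so some finite index subgroup contains $\alpha$ and misses these double cosets. In the corresponding cover, the other lifts are at distance greater than $R$ from $a$. For $R$ large, the arcs that they cut off have length less than $\delta$. These arcs are nested or disjoint, each lies in a maximal one, and the ends of the maximal ones belong to $\Lambda_a$.
\end{proof}

\subsection{Elimination}

\begin{proposition}\label{pr:TP}
If $\ell$ is stably complete, then $K_\ell$ is totally positive.
\end{proposition}

\begin{proof}
Reversing the orientation of $S$ only changes the sign of the bracket. By \eqref{eq:sym}, it is therefore enough to prove that
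$$\det\big(K_\ell(x_i,y_j)\big)_{1\leq i,j\leq k}\geq0$$
for increasing sequences in an open interval of length $1$. We argue by induction on $k$, for all surfaces and all stably complete spectra at once. The case $k=1$ is trivial.

Write $K=K_\ell$. If $y_1\leq x_1$, the first column vanishes. Otherwise, by continuity, we may assume that $a=(p,q)=(x_1,y_1)$ is an axis and that no $x_i$ equals $q$. By Lemma \ref{le:cover} and continuity again, we may pass to a finite cover and assume that $a$ is a lift of a simple closed geodesic $\alpha$, and that all the points lie in $\Lambda_a$.

Let $\ell_t$, $t\in\R$, be the integral curve of $\sL_\alpha$ through $\ell$. For $i,j\geq2$, the geodesics $(x_i,y_j)$ with $x_i<q$ all cross $a$ with the same sign $\epsilon$. Consider the matrix
$$A_t=\left(K(x_i,y_j)+(e^{\epsilon t}-1)\frac{K(x_i,q)K(p,y_j)}{K(p,q)}\right)_{2\leq i,j\leq k}.$$
If $x_i>q$, then $K(x_i,q)=0$ and $(x_i,y_j)$ does not cross $a$. So the entry of index $(i,j)$ is $(KN_t)(x_i,y_j)$ when $x_i<y_j$, and $0$ otherwise.

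Thus $A_t$ and $(K_{\ell_t}(x_i,y_j))_{2\leq i,j\leq k}$ have their positive entries in the same places. By Proposition \ref{pr:twist}, these entries have the same cross ratios. If the entry $(i,j)$ is positive, so are the entries $(2,j)$, $(i,k)$ and $(2,k)$. By \eqref{eq:kernel}, the two matrices therefore differ by positive diagonal factors on the left and on the right.

Since $\ell_t$ is stably complete, the induction hypothesis gives $\det A_t\geq0$. As $\epsilon t\to-\infty$, the matrix $A_t$ tends to the Schur complement of the entry $K(p,q)$. Hence
$$\det\big(K(x_i,y_j)\big)_{1\leq i,j\leq k}=K(p,q)\lim_{\epsilon t\to-\infty}\det A_t\geq0.\qedhere$$
\end{proof}

\section{Total positivity and the rank}

This section proves Theorem \ref{th:C}, and uses no group. We write
$$D(x_1,\dots,x_r;y_1,\dots,y_r)=\det\big(K(x_i,y_j)\big),$$
and call this minor {\em separated} if $x_1<\dots<x_r<y_1<\dots<y_r<x_1+1$. Our tool is the Desnanot--Jacobi identity: for two tuples $\mathbf x$, $\mathbf y$ of the same length,
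\begin{equation}\label{eq:DJ}
D(\mathbf x,u,u';v,\mathbf y,v')\,D(\mathbf x;\mathbf y)=D(\mathbf x,u;v,\mathbf y)\,D(\mathbf x,u';\mathbf y,v')-D(\mathbf x,u;\mathbf y,v')\,D(\mathbf x,u';v,\mathbf y).
\end{equation}

\subsection{The rank is constant}

The first lemma is a circular variant of the shadow argument of de Boor and Pinkus \cite{dBP}.

\begin{lemma}{\sc[Dichotomy]}\label{le:dich}
Let $r\geq2$. Assume that $K$ is $(r+1)$-positive and that its separated minors of order $r-1$ are positive. Then its separated minors of order $r$ are all positive or all zero.
\end{lemma}

\begin{proof}
Suppose that the separated minor $D(x_1,\dots,x_r;y_1,\dots,y_r)$ vanishes. Let $y_r<y_{r+1}<x_1+1$, and choose $u'\in(y_{r-1},y_r)$. Apply \eqref{eq:DJ} with
$$\mathbf x=(x_1,\dots,x_{r-1}),\quad u=x_r,\quad v=y_1,\quad\mathbf y=(y_2,\dots,y_r),\quad v'=y_{r+1}.$$
The left hand side is nonnegative and the first product on the right is zero. Since $K(u',y_j)=0$ for $j<r$,
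$$D(\mathbf x,u';y_1,\dots,y_r)=K(u',y_r)\,D(\mathbf x;y_1,\dots,y_{r-1})>0.$$
It follows that $D(x_1,\dots,x_r;y_2,\dots,y_{r+1})=0$.

So a separated minor remains zero when we remove its first column and add a new last one. By the second symmetry \eqref{eq:sym}, the reverse move is also allowed. Any two tuples of columns in $(x_r,x_1+1)$ can be moved to a common tuple lying to the right of both. Hence the vanishing does not depend on the columns, and by the first symmetry it does not depend on the rows. The zero set is thus open and closed in the connected space of separated configurations.
\end{proof}

\subsection{Large rank forces fast vanishing}

The second lemma is an elementary counterpart, for kernels, of the entropy bound of Potrie and Sambarino \cite{PS}.

\begin{lemma}{\sc[Decay]}\label{le:decay}
Let $r\geq2$. Assume that $K$ is $(r+1)$-positive and that its separated minors of order at most $r$ are positive. Let $V$ be a compact interval of length less than $1$. There is a constant $C$ such that, for all $N$ and all $z_0<\dots<z_N$ in $V$,
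$$\sum_{i=1}^NK(z_{i-1},z_i)^{1/(r-1)}\leq C.$$
In particular, if $K(x,y)\geq c(y-x)^s$ for $x<y$ in $V$, then $r-1\leq s$.
\end{lemma}

\begin{proof}
Inside an open interval of length $1$ containing $V$, fix points $a_1<\dots<a_r<b_1<\dots<b_r$ to the left of $V$, and $c_1<\dots<c_r$ to its right. Let $w_1<\dots<w_e$ enumerate the $b_j$, the $z_j$ and the $c_j$. Put $D_0(i)=1$ and
$$D_j(i)=D(a_1,\dots,a_j;w_{i-j+1},\dots,w_i)>0\qquad(1\leq j\leq r\leq i\leq e).$$
For $0\leq j\leq r-1$ and $a_{j+1}<x\leq\max V$, let
$$f^j_x(i)=\frac{D(a_1,\dots,a_j,x;w_{i-j},\dots,w_i)}{D_{j+1}(i)}\geq0.$$
For $i>r$, Identity \eqref{eq:DJ} gives
\begin{equation}\label{eq:incr}
f^j_x(i)-f^j_x(i-1)=\frac{D(a_1,\dots,a_{j+1},x;w_{i-j-1},\dots,w_i)\,D_j(i-1)}{D_{j+1}(i)\,D_{j+1}(i-1)}\geq0.
\end{equation}
Thus $0\leq f^j_x(i)\leq f^j_x(e)$. The last quantity involves only $x$ and the fixed points. It is therefore at most a constant $C_0$, independent of $x$ and of the $z_j$.

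For $0\leq j\leq r-2$, let $\delta_j(i)$ be the increment \eqref{eq:incr} for $x=a_{j+2}$. Then
$$\delta_j(i)=\frac{D_{j+2}(i)\,D_j(i-1)}{D_{j+1}(i)\,D_{j+1}(i-1)},\qquad\sum_{i>r}\delta_j(i)\leq C_0,\qquad\prod_{j=0}^{r-2}\delta_j(i)=\frac{D_r(i)}{D_1(i)\,D_{r-1}(i-1)}.$$
Now let $w_{i-1},w_i\in V$ and take $x=w_{i-1}$. The row of $x$ vanishes on all the columns before $w_i$, so
$$f^{r-1}_x(i)=K(w_{i-1},w_i)\frac{D_{r-1}(i-1)}{D_r(i)}.$$
Since $D_1(i)=K(a_1,w_i)$ is bounded, we obtain
$$K(w_{i-1},w_i)=f_x^{r-1}(i)\,D_1(i)\prod_{j=0}^{r-2}\delta_j(i)\leq C_1\prod_{j=0}^{r-2}\delta_j(i).$$
The inequality of arithmetic and geometric means gives the first assertion. For the second, take equally spaced points and let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:C}}

The separated minors of order $1$ are positive. Since $k-2>s$, Lemma \ref{le:decay} shows that those of order at most $k-1$ are not all positive. By Lemma \ref{le:dich}, there is $n\leq k-2$ such that the separated minors are positive up to order $n$, and all zero in order $n+1$. We have $n\leq s+1$, by Lemma \ref{le:decay} if $n\geq 2$.

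For an open interval $J$ of length less than $1$, let $\mathcal E_J$ be the span of the functions $K(x,\cdot)|_J$, for $\sup J-1<x<\inf J$. Any $n+1$ of these functions are dependent, and any $n$ of them are independent on every subinterval. So $\dim \mathcal E_J=n$, and restriction from $\mathcal E_J$ to $\mathcal E_{J'}$ is an isomorphism for $J'\subset J$. These spaces therefore glue to an $n$-dimensional space $\mathcal E$ of continuous functions on $\R$.

For each $x$, the function $K(x,\cdot)$ on $(x,x+1)$ is the restriction of a unique $\xi^*(x)\in \mathcal E$. It is determined by its values at $n$ points of this interval, hence is continuous in $x$. Let $\xi(y)\in \mathcal E^*\simeq\R^n$ be evaluation at $y$. Then $K=\langle\xi^*,\xi\rangle$ on $\Sigma$, and the statement about bases is the positivity of the separated minors of order $n$. Finally $\xi(x)$ and $\xi^*(x)$ are non-zero and $\langle\xi^*(x),\xi(x)\rangle=0$ by continuity, so $n\geq2$. \qed

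\section{Hitchin representations: proofs of the main results}

It remains to recover the representation from the curves of Theorem \ref{th:C}. We use Guichard's theorem \cite{Gui}: a representation of $\Gamma$ in $\mathsf{PSL}_n(\R)$ which admits a continuous equivariant hyperconvex curve is Hitchin.

\subsection{Proof of Theorem \ref{th:D}}

Hitchin cross ratios are totally positive by Propositions \ref{pr:leaf} and \ref{pr:TP}. Conversely, let $K$ be totally positive, with $\Gamma$-invariant cross ratio $\mu$.

\step1{The rank is finite.}
The boxes of Liouville measure $1$ form one orbit of $\mathsf{PSL}_2(\R)$, which is compact modulo $\Gamma$. So $\mu\leq s$ on these boxes, for some $s>0$. By $2$-positivity $\mu\geq0$, and subdivision gives $\mu\leq s(1+m)$ on all boxes. For $x<y$ in a compact subinterval of $(x_0,y_0)$, the quantity $e^{-m([x_0,x]\times[y,y_0])}$ is comparable to $y-x$. By \eqref{eq:kernel}, $K(x,y)\geq c(y-x)^s$ there. Theorem \ref{th:C} now provides $n$, $\xi$ and $\xi^*$.

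\step2{The group acts linearly.}
For $\gamma\in\tilde\Gamma$ we have $K(\gamma x,\gamma y)=f(x)g(y)K(x,y)$, with $f,g>0$. Hence $u\mapsto(u\circ\gamma)/g$ preserves the space $\mathcal E$, and there is $A_\gamma\in\mathsf{GL}_n(\R)$ such that
$$\xi(\gamma y)=g(y)A_\gamma\xi(y),\qquad\xi^*(\gamma x)\circ A_\gamma=f(x)\xi^*(x).$$
The determinant of $(\xi(y_1),\dots,\xi(y_n))$ has constant sign for $y_1<\dots<y_n<y_1+1$, so $\det A_\gamma>0$. Since the image of $\xi$ contains a projective frame, $\gamma\mapsto[A_\gamma]$ is a homomorphism from $\tilde\Gamma$ to $\mathsf{PSL}_n(\R)$.

\step3{The curve closes up.}
Let $\gamma$ be the lift with fixed points of a non-trivial element of $\Gamma$. Let $p<q<p+1$ be a repelling and an attracting fixed point, and let $B$ be an accumulation point of $A_\gamma^N/\|A_\gamma^N\|$. For $y\in(p,p+1)$ we have $\gamma^Ny\to q$, hence $B\xi(y)\in\R\xi(q)$. These vectors $\xi(y)$ span $\R^n$, so the image of $B$ is $\R\xi(q)$. The same argument on $(p+1,p+2)$ shows that this image is $\R\xi(q+1)$.

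Attracting fixed points are dense, so $\R\xi(y+1)=\R\xi(y)$ for all $y$. Our homomorphism therefore descends to a representation $\rho$ of $\Gamma$, and $\xi$ descends to an equivariant hyperconvex curve. By Guichard's theorem, $\rho$ is Hitchin.

\step4{The cross ratios agree.}
The matrix $B$ is now a multiple of $P_\gamma$, so $\xi(q)$ spans the image of $P_\gamma$. For $x\in(q-1,q)$, the form $\xi^*(x)\circ A_\gamma^N$ is proportional to $\xi^*(\gamma^{-N}x)$, which tends to $\xi^*(p)$. Hence $\ker\xi^*(p)=\ker P_\gamma$. For elements $\alpha,\beta$ with crossing axes $a,b$, we get $e^{-\mu(R(a,b))}=\tr(P_\alpha P_\beta)$. By \eqref{eq:T} and density, $\mu=\mu_\rho$. \qed

\subsection{Proof of Theorem \ref{th:B}}

Proposition \ref{pr:leaf} gives the first assertion and shows that the points of $\cH_n(S)$ are stably complete. Let $\ell$ be stably complete. By Proposition \ref{pr:TP}, $K_\ell$ is totally positive. By Theorem \ref{th:D}, $\mu_\ell=\mu_\rho$ for a Hitchin representation $\rho$ in some $\mathsf{PSL}_n(\R)$. By \eqref{eq:T} and Proposition \ref{pr:cross}(3), the difference $\ell-\log\lambda_1\circ\rho$ belongs to $H^1(S,\R)$. Thus $\ell\in\cH_n(S)$. \qed

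\section{Opers}

In this last section we prove Theorem \ref{th:E}. Smoothness takes the place of the group in closing up the curve.

\subsection{From kernels to opers}

Let $K$ be as in the theorem and totally positive. Theorem \ref{th:C} gives $n\leq s+1$ and curves $\xi$, $\xi^*$. By their construction these are smooth, since $K$ is smooth on $\Sigma$. The function $\langle\xi^*(x),\xi(y)\rangle$ is smooth on $\R^2$ and equals $K$ on $\Sigma$. Hence $s$ is an integer, and this function vanishes to order exactly $s$ along $y=x$ and along $y=x+1$.

The entries of the matrix
$$\big(\langle\xi^{*(i)}(x),\xi^{(j)}(x)\rangle\big)_{0\leq i,j\leq s}$$
are then zero for $i+j<s$ and non-zero for $i+j=s$. This matrix is invertible, so $n=s+1$. Moreover the Wronskians of $\xi$ and $\xi^*$ never vanish, and $\xi^*$ is the osculating hyperplane of $\xi$.

Both $\xi(x)$ and $\xi(x+1)$ are annihilated by the $n-1$ independent forms $\xi^*(x),\dots,\xi^{*(n-2)}(x)$. They are thus proportional, and $\xi$ defines a closed hyperconvex curve. Once $\xi$ is rescaled to have constant Wronskian, its coordinates are a basis of solutions of an oper with periodic coefficients. This oper is convex and has the cross ratio of $K$.

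\subsection{From opers to kernels}

The converse is classical. Consider a convex oper of order $n$ and an open interval $U$ of length $1$. No non-zero solution has $n$ distinct zeros in $U$. The oper is therefore disconjugate on $U$ and has a Pólya factorisation \cite[Chapter 3]{Cop}. Consequently, for $x<y$ in $U$,
$$|\langle\xi^*(x),\xi(y)\rangle|=w_0(x)\,w_n(y)\int_{x<t_1<\dots<t_{n-1}<y}w_1(t_1)\cdots w_{n-1}(t_{n-1})\,dt_1\cdots dt_{n-1},$$
with positive functions $w_i$. All the minors of $\mathbf 1_{x<y}$ are nonnegative, and this property is preserved by positive weights and by composition \cite{Kar}. This gives the first family of inequalities. The second follows by reversing the orientation of the circle. \qed

\begin{thebibliography}{99}

\bibitem{AT} C.~Ashley and M.~H.~Tee, \emph{The structure of the ghost and swapping algebras}, arXiv:2610.26726.

\bibitem{dBP} C.~de Boor and A.~Pinkus, \emph{The approximation of a totally positive band matrix by a strictly banded totally positive one}, Linear Algebra Appl. \textbf{42} (1982), 81--98.

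\bibitem{Bri} M.~Bridgeman, \emph{The Poisson bracket of length functions in the Hitchin component}, arXiv:1502.05975.

\bibitem{BCLS} M.~Bridgeman, R.~Canary, F.~Labourie and A.~Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. \textbf{25} (2015), 1089--1179.

\bibitem{BL} M.~Bridgeman and F.~Labourie, \emph{Ghost polygons, Poisson bracket and convexity}, arXiv:2307.04380.

\bibitem{Cop} W.~A.~Coppel, \emph{Disconjugacy}, Lecture Notes in Math. 220, Springer, 1971.

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichmüller theory}, Publ. Math. Inst. Hautes Études Sci. \textbf{103} (2006), 1--211.

\bibitem{Gol84} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem{Gol86} W.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986), 263--302.

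\bibitem{Gui} O.~Guichard, \emph{Composantes de Hitchin et représentations hyperconvexes de groupes de surface}, J. Differential Geom. \textbf{80} (2008), 391--431.

\bibitem{Hit} N.~Hitchin, \emph{Lie groups and Teichmüller space}, Topology \textbf{31} (1992), 449--473.

\bibitem{Kar} S.~Karlin, \emph{Total positivity, Vol.~I}, Stanford University Press, 1968.

\bibitem{Kha} A.~Khare, \emph{Multiply positive functions, critical exponent phenomena, and the Jain--Karlin--Schoenberg kernel}, arXiv:2008.05121.

\bibitem{Lab06} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006), 51--114.

\bibitem{Lab07} F.~Labourie, \emph{Cross ratios, surface groups, $\mathrm{PSL}(n,\mathbf R)$ and diffeomorphisms of the circle}, Publ. Math. Inst. Hautes Études Sci. \textbf{106} (2007), 139--213.

\bibitem{Lab18} F.~Labourie, \emph{Goldman algebra, opers and the swapping algebra}, Geom. Topol. \textbf{22} (2018), 1267--1348; arXiv:1212.5015.

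\bibitem{Led} F.~Ledrappier, \emph{Structure au bord des variétés à courbure négative}, Sémin. Théor. Spectr. Géom. \textbf{13} (1995), 97--122.

\bibitem{MZ} G.~Martone and T.~Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. \textbf{94} (2019), 273--345.

\bibitem{Nir} L.~Nirenberg, \emph{An abstract form of the nonlinear Cauchy--Kowalewski theorem}, J. Differential Geom. \textbf{6} (1972), 561--576.

\bibitem{Nis} T.~Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977), 629--633.

\bibitem{Otal} J.-P.~Otal, \emph{Sur la géométrie symplectique de l'espace des géodésiques d'une variété à courbure négative}, Rev. Mat. Iberoamericana \textbf{8} (1992), 441--456.

\bibitem{PPS} F.~Paulin, M.~Pollicott and B.~Schapira, \emph{Equilibrium states in negative curvature}, Astérisque \textbf{373} (2015).

\bibitem{PS} R.~Potrie and A.~Sambarino, \emph{Eigenvalues and entropy of a Hitchin representation}, Invent. Math. \textbf{209} (2017), 885--925.

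\bibitem{Sam} A.~Sambarino, \emph{Quantitative properties of convex representations}, Comment. Math. Helv. \textbf{89} (2014), 443--488.

\bibitem{Sch} I.~J.~Schoenberg, \emph{On the zeros of the generating functions of multiply positive sequences and functions}, Ann. of Math. \textbf{62} (1955), 447--471.

\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978), 555--565.

\bibitem{Sun} Z.~Sun, \emph{Rank $n$ swapping algebra for the $\mathrm{PSL}(n,\mathbb R)$ Hitchin component}, Int. Math. Res. Not. (2017), no.~2, 583--613.

\bibitem{Tho} N.~Tholozan, \emph{Teichmüller geometry in the highest Teichmüller space}, notes available on the author's web page.

\bibitem{Wol} S.~Wolpert, \emph{On the symplectic geometry of deformations of a hyperbolic surface}, Ann. of Math. \textbf{117} (1983), 207--234.

\end{thebibliography}

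\end{document}
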